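# A stable quasicrystal phase in a two-dimensional lattice model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge2$ we construct a translation-invariant nearest-neighbour Hamiltonian with finitely many states per site whose aperiodic order survives both thermal fluctuations and arbitrary small perturbations of the interaction. Throughout an open ball of interactions there is a unique invariant ground-state measure, and it is aperiodic. At all sufficiently low temperatures, every configuration in its support gives rise to a non-periodic Gibbs state, no extremal Gibbs state is periodic, and the pressure is analytic. This answers Miękisz's question on the existence of stable lattice quasicrystals, including his problem on the strict boundary property.

## 1. Introduction

### Previous results

Wang and Navascués [1] studied the convex set of nearest-neighbour marginals of translation-invariant measures on $A^{\mathbb Z^2}$. Minimising a linear functional over this set is the ground-state problem. For $|A|\le3$ the set is a polytope whose vertices come from periodic configurations. For large alphabets, aperiodic tilings make it non-semialgebraic; see also [2].

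Those aperiodic examples lie on special faces, which correspond to finely tuned interactions at zero temperature. The underlying physical question is whether aperiodic order can be a *phase*. Miękisz [3] states it as follows:

> Does there exist a classical lattice-gas model with finite-range interactions and with a uniquely ergodic non-periodic ground-state measure which is stable with respect to finite-range perturbations of interactions and with a non-periodic Gibbs state at low temperatures?

The best previous results are these.

- **Zero temperature.** Robinson's tilings are unstable [4]. Miękisz [5] constructed models stable under small perturbations of two-body potentials. He also showed that stability under general finite-range perturbations is equivalent to a *strict boundary property*. Whether any aperiodic system of finite type has that property is Open Problem 1 of [3].
- **Positive temperature.** There is a finite-range model with Gibbs states of arbitrarily large period as the temperature tends to zero [6]. There is a three-dimensional infinite-range model with non-periodic Gibbs states [7]. Miękisz and Taati [8] obtained quasicrystalline Gibbs states for a finite-range model in dimension four; their model also has a stable periodic ground state. Gács's reliable automaton gives a planar interaction with a continuum of Gibbs states [9]. The last two constructions rely on the normalisation of transition probabilities, which a general perturbation of the interaction destroys.
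- **Independent noise.** Durand, Romashchenko and Shen [10] constructed aperiodic tilings that are robust to sparse independent errors.

### The result

Distances are taken in the sup norm. Write $B(v,r)$ for the closed ball, $B_r=B(0,r)$, and $(\sigma^vx)_u=x_{u+v}$. For finite $\Lambda$, let $\partial\Lambda$ be the set of its sites with a nearest neighbour outside $\Lambda$. "Invariant" always means translation-invariant.

A *nearest-neighbour rule* on $A^{\mathbb Z^d}$ lists the allowed pairs of symbols in each coordinate direction. A bond carrying any other pair is *broken*. The Hamiltonian $H$ gives energy $1$ to each broken bond. The endpoints of the broken bonds of $x$ are its *defects*, and $D(x)$ is the set of defects. Put $X=\{x:D(x)=\emptyset\}$.

For an invariant interaction $\Phi=(\Phi_Y)$, indexed by finite nonempty sets, define
$$\|\Phi\|_a=\sum_{Y\ni0}(1+\operatorname{diam}Y)^d\,e^{a|Y|}\,\|\Phi_Y\|_\infty .$$
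The norm $\|\Phi\|_1$ is finite for every finite-range interaction, and for pair interactions decaying like $|v|^{-2d-\varepsilon}$.

**Theorem.** *For every $d\ge2$ there are a finite alphabet $A$, a nearest-neighbour rule on $A^{\mathbb Z^d}$, and constants $C,\delta,\beta_0>0$ with the following properties.*

**(a)** *$X$ is nonempty and minimal, and carries exactly one invariant probability measure $\mu_0$. No element of $X$ has a nonzero period in $\mathbb Z^2\times\{0\}$. If $f$ depends only on the sites of $B_r$, $r\ge1$, then for every configuration $x$ and finite $\Lambda$,*
$$\Big|\sum_{v\in\Lambda}f(\sigma^vx)-|\Lambda|\,\mu_0(f)\Big|\le Cr^d\|f\|_\infty\big(|\partial\Lambda|+|D(x)\cap\Lambda|\big).\tag{1}$$

*Now let $\Phi$ be any real invariant interaction with $\|\Phi\|_1<\delta$, and let $\beta>\beta_0$. Gibbs states refer to $\beta(H+\Phi)$.*

**(b)** *$\mu_0$ is the only invariant measure minimising the energy per site of $H+\Phi$.*

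**(c)** *For every $g\in X$ there is a Gibbs state $\nu_g$ such that*
$$\int|\mathcal C_v|\,d\nu_g\le e^{-\beta/6}\qquad\text{for all }v .$$
*Here $\mathcal C_v$ is the connected component of $v$ in $\{u:x_u\ne g_u\}$, for sup-norm adjacency, and is empty if $x_v=g_v$. The states $\nu_g$ are distinct, and every period of $\nu_g$ is a period of $g$.*

**(d)** *There is exactly one invariant Gibbs state $\mu$. The pressure is real-analytic in $(\beta,\Phi)$ when $\Phi$ ranges over any finite-dimensional subspace.*

**(e)** *No extremal Gibbs state is periodic, that is, has a finite orbit under translations. For almost every extremal component of $\mu$ there is a single $g\in X$ from which almost every configuration differs only in finite clusters, of total density at most $e^{-\beta/6}$.*

Inequality (1) contains the strict boundary property: if a locally admissible pattern on $\Lambda$ is extended arbitrarily, its defects in $\Lambda$ lie in $\partial\Lambda$. So (a) solves Open Problem 1 of [3], and (b) and (c) answer the quoted question, already in the plane.

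In the language of [1], part (b) says that the set of nearest-neighbour marginals has a corner with a full-dimensional normal cone whose only invariant extension is aperiodic.

The alphabet is very large, and the order is hierarchical, as in Robinson's tilings. For $d\ge3$ the elements of $X$ are constant in the last $d-2$ directions. We do not classify all non-periodic Gibbs states.

### Method

In a hierarchical tiling, a perturbation can favour one large block over another by more than the cost of the defects needed to exchange them. We remove this obstruction by making all blocks of a given level *anagrams* of each other: they contain the same tiles in different arrangements. Every local observable then has the same sum over all blocks of sufficiently high level. The same cancellation applies to the effective interactions generated by thermal fluctuations, so these can be integrated out one scale at a time.

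Self-simulation, repair of holes and islands of errors come from [9, 10]. Encoding data by the position of a mark is familiar from polyomino simulations such as [11]. The multiscale counting and coarse-graining are in the spirit of [12, 13]. The new ingredients are the anagram simulation (Lemma 1) and its use in the renormalisation argument of Sections 4–6.

We use Kleene's recursion theorem, the cluster expansion stated in Section 5, and the following standard facts about invariant absolutely summable interactions [16].

- **(G1)** The Gibbs states form a compact set, and their null sets remain null under modification of finitely many sites. Conditioning a Gibbs state on a tail-measurable map almost surely gives a Gibbs state. Every Gibbs state is a mixture of extremal ones, and these are tail-trivial.
- **(G2)** The pressure can be computed on tori. Limit points of the torus Gibbs measures are invariant Gibbs states.
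- **(G3)** If the pressure is differentiable in every finite-range direction, there is exactly one invariant Gibbs state, and it is ergodic.

## 2. The tile set

### Simulation

A Wang tile is a unit square with four edge colours, and is identified with that quadruple. A pattern is *valid* if adjacent tiles agree on their common edge.

Let $S$ be an injective map from a tile set $\tau$ to valid $\rho$-patterns on $[0,N)^2$. Translates of the patterns $S(t)$ are called *blocks*. We say that $\rho$ *simulates* $\tau$ with zoom $N$ and radius $R\ge N$ if the following hold.

- **(S1)** $S(t)$ and $S(t')$ match when placed side by side, horizontally or vertically, exactly when $t$ and $t'$ do.
- **(S2)** In any $\rho$-pattern, two overlapping blocks coincide. Two disjoint blocks that have a common unit edge, and match along all their common edges, share a whole side.
- **(S3)** If a $\rho$-pattern is valid on $B(v,R)$, then $v$ lies in a block.

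These imply the *grid property*. If $W$ is nearest-neighbour connected and a pattern is valid on $B(v,R)$ for all $v\in W$, then $W$ is covered by blocks of a single grid, and these blocks decode to a valid $\tau$-pattern.

Simulations compose. Suppose $\rho_1$ simulates $\rho_2$ with parameters $(N_1,R_1)$, and $\rho_2$ simulates $\rho_3$ with $(N_2,R_2)$. Then $\rho_1$ simulates $\rho_3$ with
$$(N_1N_2,\ R_1+N_1R_2).\tag{2}$$
Indeed, (S1) is immediate. For (S2), first align the small blocks, then decode them and apply (S2) again. For (S3), apply the grid property to $W=B(v,N_1R_2)$ and decode.

### Anagrams

**Lemma 1.** *Let $\tau$ be a tile set whose colours are $a$-bit strings. There is a tile set $\mathcal A(\tau)$ that simulates $\tau$ with some zoom $N_2\ge4$ and radius $2N_2$, such that all blocks contain the same multiset of tiles. Its colours have $O(a)$ bits. Membership in $\mathcal A(\tau)$ is decidable, uniformly, in time polynomial in $a$ with one membership query to $\tau$.*

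**Proof.** Put $q=2^{4a}$ and $m=2q+4$. Identify $\mathbb Z_q$ with $\{0,\dots,q-1\}$ and with the set of all quadruples of colours. Regard the four colours $c_W(s),c_E(s),c_S(s),c_N(s)$ of $s\in\mathbb Z_q$ as integers in $[0,2^a)$. Write $s^+=s+1\bmod q$.

*Rooms.* For each *address* $(i,j)\in\mathbb Z_q^2$ and *label* $s\in\mathbb Z_q$ we define a pattern on $[0,m)^2$, called a room. Its *core* is $[1,m-2]^2$ and its *wall* is the remaining ring of cells. Positions along each side are numbered $0,\dots,m-1$ by the coordinate parallel to that side. Each side has two marks, at the following positions.

| Side | Mark 1 | Mark 2 |
|---|---|---|
| west | $2+s$ | $2+q+c_W(s)$ if $s\in\tau$, otherwise $2q+1$ |
| south | $2+s$ | $2+q+c_S(s)$ |
| east | $2+s^+$ | $2+q+c_E(s^+)$ |
| north | $2+s^+$ | $2+q+c_N(s^+)$ |

The two positions are distinct and lie in $[2,m-3]$.

The west and south sides have the *name* $(i,j)$. The east side has the name $(i+1,j)$ and the north side $(i,j+1)$. A vertical side *transmits* mark 1 if the first coordinate of its name is nonzero. A horizontal side transmits mark 1 if the second coordinate is nonzero. A side transmits mark 2 if its name is $(0,0)$.

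There are four disjoint kinds of edge colour.

1. An edge between two core cells records the label and its own coordinates in the room.
2. An edge between the core and the wall records the side (west, east, south or north) and the mark at that position, if any.
3. An edge between two wall cells records the address, the side, and whether it is the first, the last or an intermediate such edge on that side.
4. An outer edge records the name of its side and whether it is the first, the last or an intermediate edge of that side. It also records the mark at that position, if there is one and it is transmitted.

Let $\mathcal A(\tau)$ consist of all tiles that occur in rooms. For $t\in\tau$, let $S_2(t)$ be the $q\times q$ array whose room at $(i,j)$ has address $(i,j)$ and label $t+i+j$. Thus $N_2=qm$, and $S_2$ is injective.

This array is valid, because the transmitted marks 1 agree across its internal sides. Between horizontally adjacent arrays $S_2(t)$ and $S_2(t')$, only mark 2 in the bottom row of rooms is transmitted. The two rooms concerned have labels $t-1$ and $t'$, so the arrays match exactly when $c_E(t)=c_W(t')$. The vertical case is the same. This proves (S1).

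*Equal multisets.* The core tiles of a room depend only on its label, and each label occurs $q$ times in $S_2(t)$. The multiset of wall tiles depends only on the address, because moving the marks merely permutes the tiles at positions $2,\dots,m-3$ of each side. Each address occurs once.

*Recognition.* Suppose a pattern is valid on $B(v,m)$. We show that $v$ lies in a room.

A corner tile forces a non-corner wall tile next to it, and such a tile forces a core tile next to it. A core tile forces an entire core with one label. That core forces non-corner wall tiles, with the correct marks, along its four sides. Each of the four remaining cells has two perpendicular edges of kind 3, so it carries the appropriate corner tile. The edges of kind 3 now force a single address around the ring, and the correct first and last tiles on each side. The result is a room containing $v$.

Rooms satisfy (S2). If two rooms overlap, the overlap contains a corner of the first, and this tile can occur in the second only at the same corner. If two rooms touch and match, their common segment contains the first or last edge of a side, which aligns them. Their side names then agree, so their addresses are consecutive. Property (S2) for the blocks follows.

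If a pattern is valid on $B(v,2N_2)$, then $B(v,N_2)$ is therefore covered by aligned rooms with consecutive addresses. Consider the $q\times q$ array containing $v$ that begins with address $(0,0)$. Mark 1 forces its labels to be $t+i+j$ for some $t$. The room to the west of its $(0,0)$ room is also present, and no east side has mark 2 at $2q+1$. Hence $t\in\tau$, proving (S3).

Finally, the list of wall tiles is explicit and independent of $\tau$. A core tile displays its label and position, so it can be checked with one query to $\tau$. ∎

### Self-simulation

**Proposition 2.** *There is a nonempty tile set $\tau$ that simulates itself by a map $S$, with some zoom $N\ge4$ and radius $3N$, and has the following properties.*

- **(F)** *Every valid pattern on $B_{30}\setminus B_5$ has exactly one valid extension to $B_{30}$.*
- **(B)** *For every function $F$ on $\tau^{B_1}$, the sum*
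$$\sum_{u\in[0,N)^2}F\big((\sigma^uS(y))|_{B_1}\big)$$
*has the same value for all valid $y\in\tau^{B_1}$.*

**Proof.** We insert Lemma 1 into the fixed-point construction of [10].

*Step 1: tiles that run a machine.* Let $M$ be a deterministic one-tape Turing machine and let $n\ge12$. Put $L=2^n$, $h=L/4$ and $b=n^2$, so that $4b\le h$. Define a tile set $\upsilon(M,n)$ as follows.

Each tile has coordinates $(i,j)\in\mathbb Z_L^2$. Its west and south edges display $(i,j)$, its east edge $(i+1,j)$, and its north edge $(i,j+1)$. Each edge also carries a symbol, subject to rules determined by the coordinates.

The square $Z=[2h,3h)^2$ is a computation zone. For each $0\le j<b$, four wires carry one bit each from the boundary of $[0,L)^2$ to $Z$:

- from the west, along row $h+j$ to column $2h+j$;
- from the east, along row $h+j$ to column $2h+b+j$;
- from the south, along column $h+j$ to row $h+b+j$, then east to column $2h+2b+j$;
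- from the north, along column $h+j$ to row $h+2b+j$, then east to column $2h+3b+j$.

Each wire then runs north to $Z$. Wires may cross, but they share no edge. Consecutive edges of a wire must carry the same bit.

In $Z$ we use the standard tiles for the space-time diagram of $M$. The input is the $4b$ incoming bits, the head cannot cross the sides of $Z$, the machine idles after halting, and the top row requires acceptance. All other edge symbols are blank.

Suppose that
$$M\text{ halts within }h/2\text{ steps on every input of length }4b.\tag{3}$$
Let $\rho$ be the set of accepted inputs of that length, regarded as a tile set with $b$-bit colours. A square with coordinates $[0,L)^2$ and boundary bits $t$ has exactly one valid filling $T(t)$ if $t\in\rho$, and none otherwise.

Near its boundary, $T(t)$ contains only blanks and straight wires perpendicular to the boundary. It therefore has a unique valid extension $T^+(t)$ to $[-11,L+11)^2$, obtained by continuing the coordinates and the wires. If $t$ and $t'$ match, the two extensions, placed at adjacent squares, agree on their overlap.

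*Step 2: redundancy.* Let the tiles of $\tau(M,n)$ be the valid $\upsilon(M,n)$-patterns on $B_{10}$, which we call windows. The colours of a window are its four subarrays obtained by deleting one extreme row or column. Thus adjacent windows match exactly when they agree on their overlap. This tile set is nonempty, since it contains blank windows.

Under (3), let $S_1(t)$ consist of the windows of $T^+(t)$ centred in $[0,L)^2$. By Step 1, $S_1$ is injective and satisfies (S1). The coordinates give (S2). A valid pattern of windows on $B(v,2L)$ comes from a valid $\upsilon(M,n)$-pattern on $B(v,2L+10)$, and the latter contains some $T^+(t)$ whose central square contains $v$. So $\tau(M,n)$ simulates $\rho$ with zoom $L$ and radius $2L$.

To prove (F), take a valid pattern of windows on $B_{30}\setminus B_5$. For $u\in B_{16}$, the set $B(u,10)\setminus B_5$ is nonempty and connected. So all windows centred in it assign the same tile $z_u$ to $u$. Any two adjacent sites of $B_{16}$ lie in a common given window, so $z$ is valid. The windows of $z$ fill the hole. Every valid filling must assign $z_u$ to each $u$, which gives uniqueness.

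*Step 3: the fixed point.* The tile sets $\tau(M,n)$ and $\mathcal A(\tau(M,n))$ are defined whether or not (3) holds. Their colours have at most $C_0(n+|M|)$ bits, where $|M|$ is the length of the description of $M$ and $C_0$ is absolute. Membership in them is decidable in time polynomial in $n+|M|$. The test reads the transition table of $M$ but does not run $M$.

Consider the following polynomial-time algorithm on pairs $(M,z)$. It rejects unless $|z|=4n^2$ with $n\ge12$ and $n^2\ge C_0(n+|M|)$. In that case it accepts exactly when $z\in\mathcal A(\tau(M,n))$, with colours padded by zeros to $n^2$ bits.

The usual proof of the recursion theorem [17, §6.1] gives a machine $M$ that, on input $z$, writes its own description and then runs this algorithm on $(M,z)$. This machine runs in polynomial time. Fix $n$ so large that (3) and the inequalities above hold, and put $\tau=\tau(M,n)$. Then $\rho=\mathcal A(\tau)$.

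Thus $\tau$ simulates $\rho$ and $\rho$ simulates $\tau$. By (2), $S=S_1\circ S_2$ has zoom $N=LN_2$ and radius $2L+2N\le3N$.

*Step 4: balance.* In a valid pattern, each $3\times3$ array of windows centred in a block $S_1(t)$ can be read from $T^+(t)$. The sum of $F$ over that block is therefore a function $G(t)$ of $t$ alone. The sum in (B) is the sum of $G$ over the tiles of $S_2(y_0)$. By Lemma 1 it does not depend on $y_0$. ∎

## 3. The model and its ground states

Take $A=\tau$. Impose the Wang matching rule in the first two directions, and equality of neighbouring symbols in the remaining directions.

By (2), $S^m$ is a simulation with zoom $N^m$ and radius $3(N+\dots+N^m)\le4N^m$. Call its blocks *$m$-blocks*. They are arbitrarily large valid squares, so $X\ne\emptyset$. In a tiling of the plane the $m$-blocks form a unique grid. Every planar period is therefore divisible by $N^m$ for all $m$, and so is zero.

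The next proposition collects the local properties used in the rest of the proof.

**Proposition 3.** *There is an integer $\kappa\ge2$ such that the following hold for every integer $r\ge1$.*

- **(P1) Few patterns.** *Configurations with no defect in $B_{\kappa r}$ have at most $(2r)^\kappa$ different restrictions to $B_r$.*
- **(P2) Uniqueness.** *If $x$ and $x'$ have no defect in $B_{\kappa r}$ and agree on $B_{\kappa r}\setminus B_r$, they agree on $B_r$.*
- **(P3) Repair.** *If $D(x)\cap B_{\kappa r}\subset B_r$, there is $x'$, equal to $x$ outside $B_{\kappa r}$, with $D(x')=D(x)\setminus B_r$.*
- **(P4) Balance.** *For each complex function $f$ depending only on $B_r$, there are a constant $\bar f$ and a function $\tilde f$ depending only on $B_{\kappa r}$, with $\|\tilde f\|_\infty\le\|f\|_\infty$, such that $\tilde f(x)=\bar f$ whenever $x$ has no defect in $B_{\kappa r}$. Moreover, for all $x$ and finite $\Lambda$,*
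$$\Big|\sum_{v\in\Lambda}(f-\tilde f)(\sigma^vx)\Big|\le2(3\kappa r)^d\|f\|_\infty|\partial\Lambda|.\tag{4}$$

**Proof.** Choose $\lambda=N^m$ with $Nr\le\lambda<N^2r$, and take $\kappa\ge34N^2$ sufficiently large. First let $d=2$.

(P1) By the grid property, $B_r$ is covered by at most four aligned $m$-blocks. This leaves at most $\lambda^2|A|^4$ possibilities.

(P3) Apply the grid property to $W=B_{30\lambda}\setminus B_{5\lambda}$. Give the index $w$ to the grid square containing $\lambda w$. The squares with $6\le|w|\le30$ decode to a valid pattern on $B_{30}\setminus B_5$. Fill it using (F), and apply $S^m$. This changes $x$ only in $B_{6\lambda}$ and makes it valid on $B_{30\lambda}$.

(P2) In both configurations, $B_{30\lambda}$ is covered by a grid of $m$-blocks. The blocks meeting $W$ avoid $B_r$, so they are the same for $x$ and $x'$. Hence the grids agree, and the decoded patterns agree on $B_{30}\setminus B_5$. Apply the uniqueness in (F).

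(P4) By (S2), the $m$-blocks occurring in an arbitrary configuration $x$ are disjoint. If the origin lies in one of them, let $\tilde f(x)$ be the average of $f(\sigma^vx)$ over the sites $v$ of that block. Otherwise put $\tilde f(x)=f(x)$. Only blocks meeting both $\Lambda$ and its complement contribute to (4), which proves that bound.

If $B_{\kappa r}$ contains no defect, the origin lies in the central block of a valid $3\times3$ array of $m$-blocks. The central block consists of $(m-1)$-blocks of side $\lambda/N\ge r$. The sum of $f$ over one of these is a fixed function of the $3\times3$ array of $(m-1)$-blocks around it. By (B), the total is a constant.

Now let $d\ge3$, and write sites as $(v',v'')\in\mathbb Z^2\times\mathbb Z^{d-2}$. On a ball without defects, a configuration does not depend on $v''$. This gives (P1) and (P2). It also gives (P4), with $\tilde f$ defined by averaging over the planar $m$-block through the origin.

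For (P3), consider the planar slices with $r<|v''|\le\kappa r$. They have no defects where $|v'|\le\kappa r$. Where $r<|v'|\le\kappa r$, all slices with $|v''|\le\kappa r$ agree. By the planar (P2), the slices under consideration agree for all $|v'|\le\kappa r$. Copy this common slice into $B_r$. ∎

From now on, $C$ denotes constants that depend only on $d$, $\kappa$ and $|A|$.

**Proof of (a) and (b).** By (P4), $\tilde f(\sigma^vx)=\bar f$ for every $v\in\Lambda$ at distance more than $\kappa r$ from $\partial\Lambda\cup(D(x)\cap\Lambda)$. Together with (4), this gives (1) with $\bar f$ in place of $\mu_0(f)$. Averages over large cubes therefore converge to $\bar f$ uniformly on $X$. So $X$ has a unique invariant measure $\mu_0$, and $\mu_0(f)=\bar f$.

If $f$ is the indicator of a pattern occurring in $X$, the definition of $\tilde f$ shows that $\bar f>0$. The pattern then occurs in every element of $X$. Thus $X$ is minimal and $\mu_0$ has full support in $X$.

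Let $\nu$ be any invariant measure. Integrating (1) and letting $\Lambda$ run through large cubes gives
$$|\nu(f)-\mu_0(f)|\le Cr^d\|f\|_\infty\,\nu(0\in D).$$
Apply this to each term of the energy per site $e_\Phi=\sum_{Y\ni0}\Phi_Y/|Y|$, with $r=1+\operatorname{diam}Y$. Since $\nu(e_H)\ge\frac12\nu(0\in D)$, we obtain
$$\nu(e_{H+\Phi})-\mu_0(e_{H+\Phi})\ge\big(\tfrac12-C\|\Phi\|_0\big)\,\nu(0\in D).$$
For small $\delta$ the right side is positive unless $\nu(X)=1$, that is, unless $\nu=\mu_0$. ∎

## 4. Islands of defects

Put $Q=100\kappa^2$ and $\ell_k=Q^k$. We work on $\mathbb Z^d$ and on the tori $\mathbb T=(\mathbb Z/n\mathbb Z)^d$ with $n=\ell_{K+1}$. Torus configurations are identified with periodic configurations.

A *$k$-island* of a set $D$ is a nonempty $I\subset D$ with
$$\operatorname{diam}I\le\ell_k,\qquad\operatorname{dist}(I,D\setminus I)>\ell_{k+1}/3 .$$
Distinct $k$-islands are at distance more than $\ell_{k+1}/3$. A set is *$k$-clean* if it has no $j$-island for any $j<k$. Let $\Omega_k$ be the set of configurations with $k$-clean defect set. The definition gives the following observation.

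> $(*)$ If $D$ is a union of pieces at mutual distances greater than $\ell_{k+1}/3$, then for $j\le k$ the $j$-islands of $D$ are exactly the $j$-islands of the pieces.

Let $I$ be a $k$-island of $D(x)$, with $k<K$ in the torus case. Its *anchor* $p$ is its lexicographically first point, computed in a lift in the torus case. Its *patch* is $B(p,\kappa\ell_k)$.

By (P3), the patch can be refilled so that no broken bond touches it. By (P2) with $r=\kappa\ell_k$, this filling is unique. We call this operation *repairing $I$*. It removes exactly $I$ from the defect set.

Let $E_k$ repair all $k$-islands simultaneously. This map commutes with translations, and $(E_kx)_v$ depends only on $x$ in $B(v,\ell_{k+1})$. By $(*)$, it maps $\Omega_k$ into $\Omega_{k+1}$. Define
$$x^{(0)}=x,\qquad x^{(k+1)}=E_kx^{(k)} .$$

**Lemma 4 (mass).** *If $D$ is $k$-clean, $p\in D$ and $j\le k$, then $|D\cap B(p,\ell_j/2)|\ge2^j$.*

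**Proof.** The case $j=0$ is trivial. Assume the claim for some $j<k$, and let $J=D\cap B(p,\ell_{j+1}/3+\ell_j)$. If $\operatorname{diam}J\le\ell_j$, then $J$ is a $j$-island, which is excluded. So $J$ contains two points at distance more than $\ell_j$. The balls of radius $\ell_j/2$ around them are disjoint and lie in $B(p,\ell_{j+1}/2)$. ∎

**Lemma 5 (entropy).** *Let $k\le K$ and $s\ge1$, and let $W\subset\mathbb T$ have diameter at most $\ell_{k+1}$. Consider pairs $(I,x|_W)$ in which $I\subset W$ is a $k$-clean set of $s$ points and every defect of $x$ within distance $\kappa\ell_k$ of $W$ lies in $I$. There are at most $C^s$ such pairs.*

**Proof.** Partition $\mathbb T$ into nested grids of *$j$-cubes* of side $\ell_j$, for $0\le j\le k$. Call a $j$-cube *near* if it is within distance $\kappa\ell_j$ of $I$.

By Lemma 4, $s\ge2^k$, and a maximal subset of $I$ with mutual distances greater than $\ell_j$ has at most $s2^{-j}$ points. Hence at most $Cs2^{-j}$ of the $j$-cubes are near.

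At most $C$ of the $k$-cubes meet $W$. To specify $I$, say which of them meet $I$. Then, recursively, say which children of each such cube meet $I$. This takes at most $C+\sum_jCs2^{-j}\le Cs$ bits.

Now fix $I$. Start with the $k$-cubes meeting $W$, and repeatedly subdivide the near cubes of positive level, keeping only the children that meet $W$. This covers $W$ by single sites and by cubes that are not near. The cover has at most $Cs2^{-j}$ members of level $j$.

If a $j$-cube contains $w\in W$ and is not near, then $x$ has no defect in $B(w,\kappa\ell_j)$. By (P1), at most $(2\ell_j)^\kappa$ patterns are possible on that cube. The number of restrictions $x|_W$ is therefore at most
$$\exp\Big(\sum_jCs2^{-j}(1+j)\Big)\le C^s.\qquad∎$$

For a complex invariant interaction $U$ on $\mathbb T$, write $U(x)=\sum_YU_Y(x)$. Define $\|U\|_a$ as before, using the torus metric.

**Lemma 6 (energy).** *For all torus configurations $x,x'$,*
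$$|U(x)-U(x')|\le C\|U\|_0\big(|D(x)|+|D(x')|\big).\tag{5}$$
*If $x'$ is obtained from $x$ by repairing one $k$-island $I$, where $k<K$, then*
$$|U(x)-U(x')|\le C\|U\|_0\,|I|.\tag{6}$$

**Proof.** We have $U(x)=\sum_{Y\ni0}|Y|^{-1}\sum_{v\in\mathbb T}U_Y(\sigma^vx)$. It is therefore enough to treat $\sum_{v\in\mathbb T}f(\sigma^vx)$, where $f$ depends on $B_r$ and $\|f\|_\infty\le1$, and to prove the bounds with $r^d$ in place of $\|U\|_0$.

Applying (4) to a periodic configuration and large cubes shows that this sum is unchanged when $f$ is replaced by $\tilde f$. Then (5) follows from (P4).

For (6), let $p$ be the anchor. If $r>\ell_k$, the repair changes at most $Cr^d$ terms. If $r\le\ell_k$, then $\tilde f(\sigma^vx)$ can change only when $|v-p|\le2\kappa\ell_k$. For such $v$, all defects of $x$ or $x'$ in $B(v,\kappa r)$ belong to $I$. So both values equal $\bar f$ unless $v$ is within distance $\kappa r$ of $I$. At most $Cr^d|I|$ terms change. ∎

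Inequality (6) is the purpose of the anagram construction. A repair may alter of the order of $\ell_k^d$ sites, yet its effect on any invariant interaction is bounded in terms of the number of defects it removes.

## 5. Integrating out one scale

We use the Kotecký–Preiss cluster expansion [14] in the following form; see [15, Chapter 5, Theorem 5.4].

**Cluster expansion.** Consider finitely many polymers $\omega$, with nonempty supports $\bar\omega\subset\mathbb T$ and complex weights $w_\omega$. Let $\Xi$ be the sum of $\prod w_\omega$ over all families of polymers with disjoint supports. Suppose that $|w_\omega|\le\bar w_\omega$ and
$$\sum_{\omega:\,v\in\bar\omega}\bar w_\omega\, e^{\alpha|\bar\omega|}\le\theta\le\alpha\qquad\text{for all }v.\tag{7}$$
Then
$$\Xi=\exp\sum_{m\ge1}\ \sum_{\omega_1,\dots,\omega_m}\varphi(\omega_1,\dots,\omega_m)\prod_iw_{\omega_i}.$$
The real coefficients $\varphi$ depend only on the overlap graph of the supports, and vanish unless it is connected. Moreover, for every $v$,
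$$\sum_{m\ge1}\ \sum_{\omega_1,\dots,\omega_m:\ v\in\bigcup\bar\omega_i}|\varphi(\omega_1,\dots,\omega_m)|\prod_i\bar w_{\omega_i}\le\theta.\tag{8}$$

Put $a_k=\ell_k^{-d}$ and $\eta_k=\exp(-\beta2^k/5)$.

**Proposition 7.** *If $\delta$ is small enough and $\beta$ is large enough, the following holds for all $K$ and all $k<K$. For each complex invariant interaction $U$ on $\mathbb T$ with $\|U\|_{a_k}<2\delta\beta$, there is an invariant interaction $V$ with $\|V\|_{a_{k+1}}\le\eta_k$ such that*
$$\sum_{x\in\Omega_k:\ E_kx=y}e^{-\beta H(x)-U(x)}=e^{-\beta H(y)-U(y)-V(y)}\qquad\text{for all }y\in\Omega_{k+1}.\tag{9}$$
*The interaction $V$ depends holomorphically on $U$, and is real when $U$ is real.*

**Proof.** Take $\delta$ so small that the factor $C\|U\|_0$ in Lemma 6 is at most $\beta/6$.

*Step 1: the fibres of $E_k$.* Consider pairs $\gamma=(I,\xi)$. Here $I$ is a nonempty $k$-clean set of diameter at most $\ell_k$, with anchor $p$, and $\xi$ is a pattern on $P_\gamma=B(p,\kappa\ell_k)$. Let $y^\gamma$ be $y$ overwritten by $\xi$. Say that $\gamma$ *fits* a configuration $y$ if
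$$\operatorname{dist}(I,D(y))>\ell_{k+1}/3\qquad\text{and}\qquad D(y^\gamma)=D(y)\cup I .$$
This condition depends only on $y$ in $\hat P_\gamma=B(p,\ell_{k+1})$.

Call $\gamma$ an *excitation* if it fits some configuration, and write $|\gamma|=|I|$. Lemmas 4 and 5 give
$$\sum_{\gamma\text{ anchored at }p}e^{-\beta|\gamma|/3}\le\sum_{s\ge2^k}C^se^{-\beta s/3}.\tag{10}$$

A family $\Gamma$ of excitations is *compatible* if its sets $I$ have mutual distances greater than $\ell_{k+1}/3$. Let $y^\Gamma$ be $y$ overwritten by all its patterns.

Fix $y\in\Omega_{k+1}$. By $(*)$ and the uniqueness of repairs, $\Gamma\mapsto y^\Gamma$ is a bijection from the compatible families of excitations fitting $y$ onto $\{x\in\Omega_k:E_kx=y\}$. Its inverse records the $k$-islands of $x$ and the patterns on their patches.

*Step 2: polymers.* Call a set $Y$ *long* if $\operatorname{diam}Y>\ell_k$. Let $U'$ consist of the terms of $U$ on sets that are not long. For an arbitrary configuration $y$, put
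$$z_\gamma(y)=\exp\big(-\beta[H(y^\gamma)-H(y)]-[U'(y^\gamma)-U'(y)]\big)$$
if $\gamma$ fits $y$, and $z_\gamma(y)=0$ otherwise. This function depends only on $\hat P_\gamma$. When $\gamma$ fits $y$ we have $H(y^\gamma)-H(y)\ge|\gamma|/2$, so (6) gives
$$\|z_\gamma\|_\infty\le e^{-\beta|\gamma|/3}.\tag{11}$$

No term of $H$ or $U'$ meets two patches of a compatible family. The left side of (9) is therefore $e^{-\beta H(y)-U(y)}\,\Xi(y)$, where
$$\Xi(y)=\sum_{\Gamma\text{ compatible}}\ \prod_{\gamma\in\Gamma}z_\gamma(y)\prod_{Y\text{ long}}e^{U_Y(y)-U_Y(y^\Gamma)} .$$

Write each factor of the last product as $1+(e^{U_Y(y)-U_Y(y^\Gamma)}-1)$ and expand. This gives a sum over pairs $(\Gamma,\mathcal Y)$, where $\mathcal Y$ is a family of long sets, each meeting a patch of $\Gamma$.

Call a nonempty pair $\omega=(\Gamma,\mathcal Y)$ of this kind a *polymer* if the sets $\hat P_\gamma$ and $Y$ have a connected overlap graph. Its support $\bar\omega$ is their union, and its weight is
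$$w_\omega(y)=\prod_{\gamma\in\Gamma}z_\gamma(y)\prod_{Y\in\mathcal Y}\big(e^{U_Y(y)-U_Y(y^\Gamma)}-1\big).$$
This weight depends only on $y$ in $\bar\omega$. The weight of a general pair factors over its connected components, and excitations in polymers with disjoint supports are automatically compatible. So $\Xi(y)$ is the partition function of these polymers.

*Step 3: convergence.* Put
$$\alpha=a_{k+1},\qquad\theta=e^{-\beta2^k/4},\qquad u_Y=e^{2\|U_Y\|_\infty}-1,$$
$$c(Y)=\alpha|Y|+d\log(1+\operatorname{diam}Y/\ell_k),\qquad c'(Y)=c(Y)+3\alpha|Y| .$$
Both $c$ and $c'$ are subadditive on unions with a connected overlap graph. For large $\beta$ we have $\theta\le\alpha$ for all $k$. We verify (7) with $\bar w_\omega=\|w_\omega\|_\infty e^{c(\bar\omega)}$.

A *star* $\chi$ is a single excitation $\gamma$ together with a family $\mathcal Y$ of long sets meeting $P_\gamma$. Give it the support and weight
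$$\bar\chi=\hat P_\gamma\cup\bigcup_{Y\in\mathcal Y}Y,\qquad\zeta_\chi=e^{c(\bar\chi)+\alpha|\bar\chi|}\,\|z_\gamma\|_\infty\prod_{Y\in\mathcal Y}u_Y .$$
We claim that
$$\sum_{\chi:\,v\in\bar\chi}\zeta_\chi e^{\alpha|\bar\chi|}\le\theta.\tag{12}$$

By translation invariance, the left side equals the sum over stars anchored at $0$ with an extra factor $|\bar\chi|$. Since $|\bar\chi|\le\alpha^{-1}e^{\alpha|\bar\chi|}$, it is at most
$$\alpha^{-1}\sum_{\gamma\text{ anchored at }0}\|z_\gamma\|_\infty\,e^{c'(\hat P_\gamma)}\prod_{Y\text{ long},\ Y\cap P_\gamma\ne\emptyset}\big(1+u_Ye^{c'(Y)}\big).\tag{13}$$
Here $c'(\hat P_\gamma)\le C$. Since $4\alpha\le a_k$, every long $Y$ satisfies
$$e^{c'(Y)}\le e^{a_k|Y|}(2\operatorname{diam}Y/\ell_k)^d .$$
Now use $1+(e^t-1)b\le e^{tb}$, valid for $t\ge0$ and $b\ge1$. The product in (13) is at most
$$\exp\big(2|P_\gamma|\,(2/\ell_k)^d\,\|U\|_{a_k}\big)\le e^{C\delta\beta}.$$
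By (10) and (11), the expression (13) is at most
$$C\,Q^{d(k+1)}\,e^{C\delta\beta}\sum_{s\ge2^k}C^se^{-\beta s/3}.$$
If $C\delta\le1/24$ and $\beta$ is large, this is at most $\theta$ for every $k$. This proves (12).

Consider rooted trees of stars in which the children of each vertex are distinct stars overlapping it. Weight a tree by $\prod\zeta$. Let $t_j(\chi)$ be the total weight of the trees with root $\chi$ and depth at most $j$. Then $t_0(\chi)=\zeta_\chi$ and
$$t_{j+1}(\chi)\le\zeta_\chi\exp\Big(\sum_{\chi':\ \bar\chi'\cap\bar\chi\ne\emptyset}t_j(\chi')\Big).$$
By (12) and induction, $t_j(\chi)\le\zeta_\chi e^{\alpha|\bar\chi|}$ for all $j$.

In a polymer $\omega$, assign each long set to one excitation whose patch it meets. This represents $\omega$ injectively as a connected family of stars, with $\bar w_\omega e^{\alpha|\bar\omega|}\le\prod\zeta_\chi$. If $v\in\bar\omega$, choose a spanning tree rooted at a star whose support contains $v$. The tree bound and (12) now give (7).

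*Step 4: the new interaction.* Let $-V_Y(y)$ be the sum of the terms in the cluster expansion of $\Xi(y)$ with $\bigcup\bar\omega_i=Y$. Then $V$ is an invariant interaction and (9) holds. Since
$$(1+\operatorname{diam}Y)^de^{\alpha|Y|}\le\ell_k^d\,e^{c(Y)},$$
inequality (8) gives $\|V\|_{a_{k+1}}\le\ell_k^d\theta\le\eta_k$ for large $\beta$.

The partial sums defining $V_Y(y)$ are holomorphic in $U$, uniformly bounded, and real for real $U$. Their limit has the same properties. ∎

## 6. The low-temperature phase

Let $\|\Phi\|_1<\delta$. Periodise $\Phi$: for $Y'\subset\mathbb T$, sum $\Phi_Y$ over one set $Y$ from each $n\mathbb Z^d$-orbit that projects onto $Y'$. This does not increase the norm. Let $U_0$ be $\beta$ times the result.

Take $\beta_0$ so large that $\sum_k\eta_k<\delta\beta$. Since $a_0=1$ and the $a_k$ decrease, Proposition 7 can be applied repeatedly. It gives interactions $U_{k+1}=U_k+V_k$ with
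$$\|U_k\|_{a_k}<2\delta\beta\qquad(0\le k\le K).$$

For real $\Phi$, let $\mathbb P_n$ be the torus Gibbs measure and $Z_n$ its partition function. By (9), the law of $x^{(k)}$ under $\mathbb P_n$ is
$$\mathbb P_n(x^{(k)}=y)=Z_n^{-1}e^{-\beta H(y)-U_k(y)},\qquad y\in\Omega_k.\tag{14}$$

### The top scale and the proof of (d)

Restrict an element of $X$ to a cube of side $n$, regard it as a torus configuration, and apply $E_0,\dots,E_{K-1}$. The result is a configuration $y^*\in\Omega_K$, independent of $\Phi$, with $|D(y^*)|\le2dn^{d-1}$. For real $\Phi$, the term $y^*$ alone gives
$$Z_ne^{U_K(y^*)}\ge e^{-C\beta n^{d-1}}.$$

Every torus configuration has a defect, because $X$ has no periodic element. By (5), and Lemma 5 with $W=\mathbb T$ and $k=K$,
$$\sum_{y\in\Omega_K}e^{|D(y)|}\,e^{-\beta H(y)-U_K(y)+U_K(y^*)}\le e^{C\beta n^{d-1}}\sum_{s\ge1}C^se^{-\beta s/3}\le e^{C\beta n^{d-1}} .$$
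These two bounds, with Jensen's inequality, give
$$|\log Z_n+U_K(y^*)|\le C\beta n^{d-1},\qquad\mathbb E_n|D(x^{(K)})|\le C\beta n^{d-1}.\tag{15}$$

Fix $\beta$ and a finite-dimensional space of real interactions. On the ball $\|\Phi\|_1<\delta$ of its complexification, the functions $\Phi\mapsto-n^{-d}U_K(y^*)$ are holomorphic and bounded by $2\delta\beta$. By (15) and (G2), they converge at real points to the pressure. By Vitali's theorem the pressure is analytic in $\Phi$.

A small change of temperature can be absorbed in $\Phi$, because
$$\beta'(H+\Phi')=\beta(H+\Phi'')\qquad\text{with}\qquad\Phi''=\tfrac{\beta'}{\beta}(H+\Phi')-H .$$
So the pressure is jointly analytic. By (G3) there is exactly one invariant Gibbs state $\mu$, which proves (d). By (G2), $\mathbb P_n\to\mu$ on local events.

### Islands are rare

Call a pair $(k,p)$ *active* if $p$ is the anchor of a $k$-island of $D(x^{(k)})$.

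On the torus, condition on $x^{(k+1)}=y$ and write $x^{(k)}=y^\Gamma$. By (6), deleting an excitation $\gamma$ from $\Gamma$ multiplies the weight (14) by at least $e^{\beta|\gamma|/3}$. Deleting prescribed excitations is injective on the families containing them. So distinct prescribed excitations $\gamma_i$ all occur with conditional probability at most $\prod_ie^{-\beta|\gamma_i|/3}$. By (10), any $j$ prescribed distinct pairs of level $k$ are all active with conditional probability at most $\eta_k^j$.

The configuration $x^{(k+1)}$ determines everything at higher levels. Applying the last bound level by level, starting from the lowest, gives
$$\mathbb P_n\big(\text{all }(k_i,p_i)\text{ are active}\ \big|\ x^{(m)}\big)\le\prod_i\eta_{k_i}\tag{16}$$
for any distinct pairs with $k_i<m\le K$.

A defect of $x^{(k)}$ either belongs to an island repaired at some level $j\ge k$, or survives in $x^{(K)}$. By (15), (16) and translation invariance,
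$$\mathbb P_n\big(0\in D(x^{(k)})\big)\le\sum_{j\ge k}(3\ell_j)^d\eta_j+C\beta/n .$$
The event is local, so
$$\mu\big(0\in D(x^{(k)})\big)\le\sum_{j\ge k}(3\ell_j)^d\eta_j.\tag{17}$$

### The underlying ground state is a tail observable

Call $x$ *regular* if $x^{(k)}$ has no defect in $B_{\ell_{k+1}}$ for all large $k$. The $\eta_k$ decay doubly exponentially, so (17) and the Borel–Cantelli lemma show that $\mu$-almost every $x$ is regular.

For regular $x$ and large $k$, the map $E_k$ does not change $x^{(k)}$ on $B_{\ell_k}$. Hence the limit
$$\pi(x)=\lim_{k\to\infty}x^{(k)}$$
exists and belongs to $X$.

Let $\Omega^*$ be the set of $x$ such that every finite modification of every translate of $x$ is regular. This is an invariant tail event, and $\mu(\Omega^*)=1$ by (G1). On $\Omega^*$ the map $\pi$ commutes with translations. By (a), its law under $\mu$ is $\mu_0$.

Suppose $x,x'\in\Omega^*$ agree outside $B_r$. Then $x^{(k)}$ and $x'^{(k)}$ agree outside the ball of radius $r+\ell_1+\dots+\ell_k$, and this radius is at most $2\ell_k$ for large $k$. For large $k$ neither has a defect in $B_{2\kappa\ell_k}$, so they are equal by (P2). Thus $\pi(x)=\pi(x')$. Extended by a constant outside $\Omega^*$, the map $\pi$ is therefore tail-measurable.

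### Proof of (c)

By (G1), $\nu_g=\mu(\,\cdot\mid\pi=g)$ is a Gibbs state for $\mu_0$-almost every $g$.

Integrate (16) over $\{x^{(m)}\in G\}$, where $G$ is a cylinder event. Let $n\to\infty$, and then let $m\to\infty$. Since $G$ is arbitrary, for almost every $g$ and all finite families of distinct pairs,
$$\nu_g\big(\text{all }(k_i,p_i)\text{ are active}\big)\le\prod_i\eta_{k_i}.\tag{18}$$

Every site where $x$ differs from $\pi(x)$ lies in the patch of an active pair. So if $u\in\mathcal C_v$, there is a sequence of distinct active pairs whose first patch contains $v$, whose last patch contains $u$, and whose consecutive patches are at distance at most $1$.

Put $b_k=(5\kappa\ell_k)^d$. A patch of level $k$ has at most $b_k$ sites, and a site lies in at most $b_k$ possible patches of that level. At most $b_kb_{k'}$ possible patches of level $k'$ are within distance $1$ of a given patch of level $k$. Summing (18) over all sequences gives
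$$\int|\mathcal C_v|\,d\nu_g\le\sum_{m\ge1}\Big(\sum_{k\ge0}b_k^2\,\eta_k\Big)^m\le e^{-\beta/6}$$
for large $\beta$.

Now take any $g\in X$. Since $\mu_0$ has full support, there are $g_i\to g$ for which $\nu_{g_i}$ is a Gibbs state satisfying this bound. Any limit point of $\nu_{g_i}$ is a Gibbs state. It satisfies the bound relative to $g$, because $\min(|\mathcal C_v|,R)$ is a local function of $(x,g)$ for each $R$.

In particular, $\nu_g(x_v\ne g_v)<1/2$ for all $v$. So $g_v$ is the most likely symbol at $v$ under $\nu_g$. Hence the states $\nu_g$ are distinct, and every period of $\nu_g$ is a period of $g$.

### Proof of (e)

Suppose an extremal Gibbs state $\nu$ has a finite orbit. The average over its orbit is an invariant Gibbs state, so it equals $\mu$. Therefore $\nu(\Omega^*)=1$.

Since $\nu$ is tail-trivial, $\pi$ is $\nu$-almost surely equal to a single $g\in X$. Every translation preserving $\nu$ then fixes $g$. These translations form a subgroup of finite index, which contains a nonzero vector of $\mathbb Z^2\times\{0\}$. This contradicts (a).

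Finally, the cluster bound for the conditional measures $\mu(\,\cdot\mid\pi=g)$ shows that, $\mu$-almost surely, the set $\{v:x_v\ne\pi(x)_v\}$ has only finite components. By the ergodic theorem, its density is $\mu(x_0\ne\pi(x)_0)\le e^{-\beta/6}$. Both statements hold almost surely under almost every extremal component of $\mu$, and under each such component $\pi$ is almost surely constant. This completes the proof of the theorem. ∎
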